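\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\K}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\leb}{\operatorname{Leb}}

\begin{document}

\title[Inducing techniques for rare collisions]{Inducing techniques for rare collisions and the long-time validity of the Kac and Boltzmann equations for hard discs in a Sinai billiard}
\author{Claude}
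\date{Autonomous unpublished manuscript}
\keywords{Inducing techniques, shadow sets, hard discs, Sinai billiards, Kac's master equation, Boltzmann equation}
\subjclass[2020]{37A50, 37C83, 37C50, 82C40, 35Q20}

\begin{abstract}
We derive Kac's master equation and the nonlinear, spatially homogeneous Boltzmann equation from Newton's laws, for $N$ hard discs of diameter $\eps$ in a finite horizon Sinai billiard. The number $N$ may grow like a small power of $1/\eps$ and the initial data may be far from equilibrium. The approximation is uniform up to $\exp(\eps^{-\kappa})$ collisions per particle, so it includes the relaxation of the gas to the Maxwellian. The proof rests on an abstract theorem by which very small perturbations of a semi-dispersing billiard can be absorbed in an almost measure preserving change of the initial condition. This gives an induced system that forgets positions and directions, and collisions are then studied through their shadow in its base.
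\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Visits to a small set are often easier to count for an induced system than for the original one. This principle goes back to \cite{BSTV03}, where the target lies in the base of the inducing scheme. Zweim\"uller \cite{Zwe19} treated the first visit to a target outside the base by passing to its \emph{shadow}, the set of points of the base that reach the target before coming back. Bansard-Tresse and Freitas \cite[Theorem 2.7]{BF23} showed that the shadow determines the whole process of visits under two conditions. The time spent between the shadow and the target must be negligible, and an orbit leaving the target must typically see the base before it sees the target again. Here we take the rare event point of view to kinetic theory, where the event is a collision between two particles and similar conditions appear.

Lanford \cite{Lan75} derived the Boltzmann equation from the dynamics of hard spheres, in the Boltzmann--Grad limit, for a fraction of the mean free time. Illner and Pulvirenti \cite{IP89} obtained all times for a small cloud dispersing in vacuum. Deng, Hani and Ma \cite{DHM24,DHM25} reached any fixed time on which the equation has a regular solution; see the survey \cite{BGSS26}. Their estimates, like those for a tagged particle in \cite{BGS16}, allow a number of collisions per particle bounded by a power of $\log|\log\eps|$, where $\eps$ is the diameter. Kac \cite{Kac56} proposed another route, in which the dynamics is replaced by a Markov jump process on the velocities. The passage from that process to the Boltzmann equation is well understood \cite{Szn84,MM13}. The replacement itself is a postulate, and the problem we address is to justify it from mechanics.

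A natural setting is a very dilute gas in a chaotic container, whose walls randomise positions and directions between collisions. Rare interaction limits of billiard systems were put forward by Gaspard and Gilbert \cite{GG08}. The obstacle, discussed in \cite{BGNST17,BGST20}, is that several interacting discs form a high dimensional semi-dispersing billiard, to which the mixing theory of planar billiards does not apply. For discs sharing a Sinai table, the closest result that we know is due to Dolgopyat and N\'andori \cite{DN16}. They proved that, for two discs and almost every ratio of speeds, the time of the \emph{first} collision is asymptotically exponential.

Our purpose is to describe the whole evolution. In Theorem~\ref{thm:kac} we show that the energies of $N\le\eps^{-\kappa}$ discs follow Kac's process, and that the law of the gas is given by the master equation up to $\exp(\eps^{-\kappa})$ mean free times. In Theorem~\ref{thm:boltz} we deduce the nonlinear Boltzmann equation, uniformly on the same time interval. To our knowledge, neither equation had been derived from Newton's laws on such a time scale. The exponent $\kappa>0$ is small, and our gas is more dilute than in the Boltzmann--Grad scaling $N\eps\asymp1$. This is why the limit is homogeneous and isotropic. We make no claim about that scaling.

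The proof goes through a randomly perturbed gas. In Section~\ref{sec:abstract} we prove a shadowing theorem that requires no hyperbolicity and controls the distortion of the measure. In Section~\ref{sec:kac} it allows us to add tiny random kicks to the gas at a negligible cost. We induce on the instants at which the kicks have refreshed all positions and directions, and we prove estimates that resemble the two conditions of \cite{BF23}. The only mixing estimate used concerns a single particle. Section~\ref{sec:boltz} treats the Boltzmann equation.

\section{Almost measure preserving shadowing}\label{sec:abstract}

Let $\mathcal M=\T^d\times\R^d$, with points $x=(q,v)$ and tangent vectors $y=(\xi,w)$, and put $\mathcal Q(y)=\langle\xi,w\rangle$. For $0\le k<n$, let $f_k,g_k\colon U_k\to\mathcal M$ be $C^2$ maps on open subsets of $\mathcal M$. The $f$-orbit of $x$ is $\mathbf x=(x_0,\dots,x_n)$, where $x_0=x$ and $x_{k+1}=f_k(x_k)$. We define $g$-orbits in the same way. Fix $\Lambda\ge\max\{n,d,100\}$.

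\begin{defn}[Regular point]\label{def:reg}
A point $x$ is \emph{$\Lambda$-regular} if its $f$-orbit is defined and, for every $k<n$:
\begin{enumerate}
\item[(R1)] the ball $B(x_k,\Lambda^{-1})$ lies in $U_k$, and $\|Df_k\|,\|D^2f_k\|\le\Lambda$ on it;
\item[(R2)] for every $y=(\xi,w)$, the vector $y'=(\xi',w')=Df_k(x_k)y$ satisfies
\[
\mathcal Q(y')-\mathcal Q(y)\ge\Lambda^{-1}\big(|w|^2+(|\xi'|-|\xi|)^2\big).
\]
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:abstract}
Let $G$ be a Borel set of $\Lambda$-regular points. Assume that $\|g_k-f_k\|_{C^1}\le\zeta\le\Lambda^{-20}$ on all the balls in \textup{(R1)}. Then there is an injective map $\Theta\colon G\to\mathcal M$, locally the restriction of a $C^1$ diffeomorphism, such that for every $x\in G$:
\begin{enumerate}
\item[(i)] the $g$-orbit of $\Theta x$ stays within $2\Lambda^7\zeta$ of the $f$-orbit of $x$;
\item[(ii)] $\big|\log|\det D\Theta(x)|\big|\le\Lambda^{18}\zeta$.
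\end{enumerate}
\end{thm}

\begin{rem}
The monotonicity of $\mathcal Q$ is a classical tool for billiards \cite{LW95}, and so is shadowing by an inverse function theorem in a space of sequences \cite{CLP89}. What we need from their combination is (ii), with constants that are polynomial in the length of the orbit.
\end{rem}

\begin{proof}
On sequences close to the $f$-orbit $\mathbf x$ of $x\in G$, define
\[
\Gamma_f(\mathbf z)=\big(q(z_0),\ q(z_n),\ (z_{k+1}-f_k(z_k))_{0\le k<n}\big),
\]
and define $\Gamma_g$ likewise. Source and target both have dimension $2d(n+1)\le4\Lambda^2$. We give them the maximum of the Euclidean norms of the components. Let $L=D\Gamma_f(\mathbf x)$. We claim that
\begin{equation}\label{eq:inverse}
\|L^{-1}\|\le\Lambda^7.
\end{equation}
Suppose that $\|L\mathbf y\|\le1$ and $Y:=\|\mathbf y\|\ge1$. With $y_k'=Df_k(x_k)y_k$, we have $|\xi_0|,|\xi_n|\le1$ and $|y_{k+1}-y_k'|\le1$. Hence
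\[
\sum_{k<n}\big(\mathcal Q(y_k')-\mathcal Q(y_k)\big)
=\mathcal Q(y_n)-\mathcal Q(y_0)+\sum_{k<n}\big(\mathcal Q(y_k')-\mathcal Q(y_{k+1})\big)\le(2+3n)Y\le5\Lambda Y.
\]
By (R2), both $|w_k|$ and $\big||\xi_k'|-|\xi_k|\big|$ are at most $3\Lambda\sqrt Y$ for $k<n$. Summing the increments of $|\xi_k|$ gives $|\xi_k|\le5\Lambda^2\sqrt Y$. Thus $|y_k|\le8\Lambda^2\sqrt Y$ for $k<n$, and $|y_n|\le9\Lambda^3\sqrt Y$. It follows that $Y\le81\Lambda^6$, which proves \eqref{eq:inverse}.

On the ball $\mathcal V$ of radius $\Lambda^{-9}$ about $\mathbf x$, both $L^{-1}D\Gamma_f$ and $L^{-1}D\Gamma_g$ are within $\Lambda^{-1}+\Lambda^7\zeta\le1/2$ of the identity. So $\Gamma_f$ and $\Gamma_g$ are injective on $\mathcal V$. Moreover,
\[
\mathbf z\mapsto\mathbf z-L^{-1}\big(\Gamma_g(\mathbf z)-\Gamma_f(\mathbf x)\big)
\]
is a $\frac12$-contraction on $\mathcal V$ which moves $\mathbf x$ by at most $\Lambda^7\zeta$. Its fixed point $\mathbf x'$ is a $g$-orbit within $2\Lambda^7\zeta$ of $\mathbf x$, with the same initial and final positions. Set $\Theta x=x_0'$. This gives (i).

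If $\Theta x=\Theta\bar x$, the two $f$-orbits are within $4\Lambda^7\zeta<\Lambda^{-9}$ of each other and have the same image under $\Gamma_f$. Hence $x=\bar x$. The implicit function theorem and uniqueness in $\mathcal V$ show that $\Theta$ is locally the restriction of a $C^1$ map.

Let $\pi_f(x)=(q(x_0),q(x_n))$, and define $\pi_g$ with the $g$-orbit. The change of variables $\mathbf z\mapsto(z_0,(z_{k+1}-f_k(z_k))_k)$ is triangular with Jacobian $1$. In the new variables $L$ is block triangular, with diagonal blocks $D\pi_f(x)$ and the identity. So $|\det L|=|\det D\pi_f(x)|$, and the same holds for $L'=D\Gamma_g(\mathbf x')$ and $D\pi_g(\Theta x)$. Since $\pi_g\circ\Theta=\pi_f$, we get
\[
|\det D\Theta(x)|=|\det(L^{-1}L')|^{-1}.
\]
Finally $\|L^{-1}L'-I\|\le\Lambda^7(2\Lambda^8\zeta+\zeta)\le3\Lambda^{15}\zeta$. The logarithm in (ii) is therefore at most $4\Lambda^2\cdot6\Lambda^{15}\zeta\le\Lambda^{18}\zeta$ in absolute value.
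\end{proof}

\section{Kac's master equation for hard discs in a Sinai billiard}\label{sec:kac}

Let $\D$ be the complement in $\T^2$ of finitely many convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature. We assume finite horizon: every line meets the interior of a scatterer. Let $\phi^r$ be the unit speed billiard flow on $\Omega=\D\times S^1$, and let $m$ be the normalised Lebesgue measure on $\Omega$.

We consider $N$ discs of unit mass and diameter $\eps$. As in \cite{DN16}, their centres move in $\D$ and are reflected at $\partial\D$. The discs collide elastically with each other. Put
\[
\X=(\D\times\R^2)^N,\qquad \CC=\{x\in\X:|q_i-q_j|\le\eps\text{ for some }i\ne j\}.
\]
The contact set $\CC$ is our target. The hard disc flow $\Phi^s$ is defined almost everywhere on $\X\setminus\CC$ and preserves Lebesgue measure \cite[Chapter 6]{CFS82}. In the \emph{free} flow the discs pass through each other. An \emph{encounter} is an instant at which the distance between two free discs decreases through $\eps$. We measure time in kinetic units by writing
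\[
x(t)=\Phi^{t\,t_\eps}x,\qquad t_\eps=\frac{|\D|}{N\eps}.
\]
Let $E(x)=(|v_i|^2/2)_{i\le N}$. For $E\in(0,\infty)^N$, let $\mu_E$ be the law on $\X$ under which the energies equal $E$ and the pairs $(q_i,v_i/|v_i|)$ are independent with law $m$.

\begin{defn}[Kac's process]
For $a,b\ge0$, define a measure $J(a,b;\cdot)$ on $[0,a+b]$ by
\begin{equation}\label{eq:J}
J(a,b;A)=\frac1{4\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\mathbf 1_A(a\sin^2\alpha+b\cos^2\beta)\,\big|\sqrt{2a}\cos\alpha-\sqrt{2b}\cos\beta\big|\dd\alpha\dd\beta.
\end{equation}
Kac's process $\K(t)$ is the Markov jump process on $[0,\infty)^N$ in which, for each $i<j$, the pair $(E_i,E_j)$ jumps to $(a',E_i+E_j-a')$ at rate $N^{-1}J(E_i,E_j;\mathrm da')$. We write $\mathcal J(E,\mathrm dE')$ for its jump kernel and $P_t$ for its transition kernel.
\end{defn}

This is the hard disc process of \cite{Kac56} with uniformly distributed directions: $\alpha$ and $\beta$ are the angles between the velocities and the line of centres. It is reversible for Lebesgue measure. We shall use two published results.

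\begin{enumerate}
\item[(P1)] \emph{Mixing for one particle} \cite{BDL18}. There are $C,\upsilon>0$ such that, for all Lipschitz functions $u_1,u_2$ on $\Omega$ and all $r\ge0$,
\[
\Big|\int u_1\cdot u_2\circ\phi^r\dd m-\int u_1\dd m\int u_2\dd m\Big|\le Ce^{-\upsilon r}\|u_1\|_{\rm Lip}\|u_2\|_{\rm Lip}.
\]
\item[(P2)] \emph{Spectral gap} \cite{Sas15}. Up to a constant factor, $J$ is the two dimensional Gaspard--Gilbert kernel. The chain in which only the pairs $(i,i+1)$ jump, with rates $J$, has spectral gap at least $c\sqrt{\mathcal E/N}\,N^{-2}$ for the uniform measure on $\{\sum_iE_i=\mathcal E\}$. By comparison of Dirichlet forms, $\K$ has gap at least $c\sqrt{\mathcal E/N}\,N^{-3}$ there.
\end{enumerate}

Let $\kappa>0$ and put $M=\eps^{-\kappa}$.

\begin{defn}[Admissible data]
Let $2\le N\le M$. A probability density $\rho$ on $\X\setminus\CC$ is \emph{admissible} if:
\begin{enumerate}
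\item[(A1)] it vanishes where the total energy exceeds $M$;
\item[(A2)] its two-particle marginal densities are bounded by $M$;
\item[(A3)] it is the restriction of a function on $\T^{2N}\times\R^{2N}$ whose supremum and Lipschitz constant are at most $e^M$.
\end{enumerate}
\end{defn}

We write $\mu_\infty$ for the law on $\X$ whose density depends only on the total energy, and which gives the total energy the same distribution as $\rho$ does.

\begin{thm}\label{thm:kac}
There is an absolute constant $\kappa>0$ such that the following holds for every table $\D$ and all $\eps<\eps_0(\D)$. Let $x$ have an admissible density, and let $\K$ start from the law of $E(x)$.
\begin{enumerate}
\item[(i)] There are $\tau\in(0,\sqrt\eps)$ and a coupling of $x$ and $\K$ with the following property. With probability at least $1-\eps^\kappa$, for every integer $0\le k\le\eps^{-\kappa}/\tau$, there is at most one collision between discs during $[k\tau,(k+1)\tau]$, and
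\[
|E(x(k\tau))-\K(k\tau)|\le\exp(-\eps^{-\kappa}).
\]
\item[(ii)] For each $t\in[\sqrt\eps,\exp(\eps^{-\kappa})]$, one can couple $x$ with a point $y$ of law $\EE\mu_{\K(t)}$ so that
\[
\PP\big(|x(t)-y|>\exp(-\eps^{-\kappa})\big)\le\eps^\kappa.
\]
\item[(iii)] For each $t\in[\eps^{-8\kappa},\exp(\eps^{-\kappa})]$, the same is true with $y$ of law $\mu_\infty$.
\end{enumerate}
\end{thm}

The proof occupies the remainder of this section.

\subsection{Parameters and preliminary estimates}

\begin{nota}
Throughout, $\eps$ is small, and $c,C>0$ depend only on $\D$. We write $A\lesssim B$ if $A\le M^pB$ for an absolute constant $p$, which in particular does not depend on $\kappa$. We choose $\kappa$ last, small in terms of these finitely many constants. For measures, $\|\cdot\|$ is the total variation norm. Set
\[
\eta=\eps^{1/10},\quad \ell=\eta^{-2},\quad h=\eta^{-3},\quad \tau=\frac{h+\ell}{t_\eps},\quad \gamma=e^{-M^2},\quad \delta=e^{-M^3}.
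\]
Then $c\eps h\le\tau\lesssim\eps h=\eta^7$. All energy vectors below have total energy at most $M$.
\end{nota}

\begin{lem}\label{lem:J}
For $a,b>0$ and Borel $A\subset[0,a+b]$,
\[
\frac{c\,|A|}{\sqrt{a+b}}\le J(a,b;A)\le C\sqrt{|A|}.
\]
In particular, the total mass of $J(a,b;\cdot)$ is comparable to $\sqrt{a+b}$.
\end{lem}

\begin{proof}
The weight in \eqref{eq:J} is at most $C\sqrt{a+b}$. If $a\ge b$, then for fixed $\beta$ the admissible $\alpha$ form a set of measure at most $C\sqrt{|A|/a}$. If $b>a$, fix $\alpha$ instead. This gives the upper bound.

For the lower bound, keep only the angles whose cosines have opposite signs, and put $X=a\cos^2\alpha$, $Y=b\cos^2\beta$. Let $0\le u<b$ and $r=\min\{a,b-u\}$. With $Y=X+u$, the density of $J(a,b;\cdot)$ at $a+u$ is at least
\[
c\int_0^r\frac{(\sqrt X+\sqrt Y)\dd X}{\sqrt{X(a-X)Y(b-Y)}}\ge\frac{c}{\sqrt{a+b}}\int_0^r\frac{\dd X}{\sqrt{X(r-X)}}=\frac{c\pi}{\sqrt{a+b}}.
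\]
The case $u<0$ is symmetric.
\end{proof}

\begin{lem}\label{lem:avoid}
Let $\mathcal B\subset[0,M]^2$ be a Borel set of area $\omega\le1$. The probability that $(\K_i(t),\K_j(t))\in\mathcal B$ for some $i\ne j$ and some $t\le2M^7$ is $\lesssim\omega^{1/4}$.
\end{lem}

\begin{proof}
Fix $i\neq j$. Let $\mathcal B_1,\mathcal B_2,\mathcal B_3$ be the sets of values of $a$, $b$ and $a+b$, respectively, for which the corresponding section of $\mathcal B$ has length greater than $\sqrt\omega$. Each has length at most $C\sqrt\omega$. By (A1) and (A2), with probability $\lesssim\sqrt\omega$ one of the events
\[
\K_i\in\mathcal B_1,\qquad \K_j\in\mathcal B_2,\qquad \K_i+\K_j\in\mathcal B_3,\qquad (\K_i,\K_j)\in\mathcal B
\]
holds at time $0$. By Lemma~\ref{lem:J}, each of the first three is entered at rate at most $C\omega^{1/4}$. For the third, note that the sum changes only when $i$ or $j$ collides with another particle. Every jump of $(\K_i,\K_j)$ preserves $a$, $b$ or $a+b$. So, while the first three events fail, the fourth is also entered at rate at most $C\omega^{1/4}$. Integrate in time and sum over the pairs.
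\end{proof}

\subsection{The kicked flow and the induced system}

Let $\psi$ be a smooth probability density supported in the unit ball of $\R^3$, and put $\psi_\delta=\delta^{-3}\psi(\cdot/\delta)$. A \emph{kick} adds to the position and the angle of the velocity of each disc an independent vector with density $\psi_\delta$. It preserves the energies and Lebesgue measure. A \emph{cycle} consists of
\[
\text{the flow for time }h,\quad\text{a kick},\quad\text{the flow for time }\ell,\quad\text{a kick}.
\]
It lasts $\tau$ kinetic units. The \emph{kicked flow} repeats cycles with independent kicks. It is killed if it lies outside $\X\setminus\CC$ initially or after a kick. Its states $X_0,X_1,\dots$ at the ends of the cycles form a killed Markov chain, which is our induced system. Any measure whose density depends only on the total energy is subinvariant for the kicked flow.

In a \emph{free cycle} we use the free flow, and a disc is removed only if it is kicked into a scatterer. Starting from $\mu_E$, the discs are then independent. Each has law at most $m$ at all times, and each is removed with probability at most $C\delta$. Take one such disc and an independent point which, apart from kicks, moves with speed at most $\sqrt{2M}$. Then
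\begin{equation}\label{eq:contact}
\PP(\text{they come within distance $\eps$ during the cycle})\lesssim\eps h.
\end{equation}
Indeed, at the preceding multiple of $\eps$ their distance is at most $C\sqrt M\eps$, and at each given time this has probability $\lesssim\eps^2$.

\begin{lem}\label{lem:refresh}
Start from any point of $\X$ whose energies $E_i$ are all at least $\eta^2$. Apply a kick, the free flow for time $\ell$, and a second kick. On the event that no disc is removed, the law of the result is at most $(1+\delta)^N\mu_E$.
\end{lem}

\begin{proof}
By independence it suffices to consider one disc, starting at $z\in\Omega$. It travels a length $r\ge\eta\ell=\eta^{-1}$. By (P1), its final density at $z'\in\Omega$ is
\[
\int_\Omega\psi_\delta(z_1-z)\,\psi_\delta(z'-\phi^rz_1)\dd z_1\le\frac1{|\Omega|}+C\delta^{-8}e^{-\upsilon/\eta}\le\frac{1+\delta}{|\Omega|},
\]
since $\eta^{-1}\ge M^4$ for small $\kappa$.
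\end{proof}

\begin{prop}\label{prop:shadow}
Let $\rho$ be admissible and fix $t\le e^M$. The hard disc flow and the kicked flow, both started from $\rho$, can be coupled so that the following holds with probability at least $1-\sqrt\gamma$, in all cycles that begin by kinetic time $e^M$:
\begin{enumerate}
\item[(i)] the kicked flow is not killed;
\item[(ii)] the two flows have the same number of collisions between discs in each cycle;
\item[(iii)] their states are within $\sqrt\delta$ at both ends of each cycle and at time $t$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in the region where the total energy is at most $M$. Its volume, the length $T$ of the time interval, $1/\eps$ and $e^M$ are all at most $\gamma^{-o(1)}$.

The gas is a billiard in a domain $\{\varphi_a\ge0\text{ for all }a\}\subset\T^{2N}$. Here $\varphi_a$ is either the signed distance from a centre to a scatterer, or $|q_i-q_j|-\eps$. Where $|\varphi_a|\le\eps/2$, the function $\varphi_a$ is convex and $C^3$, its derivatives are at most $\gamma^{-o(1)}$, and $|\nabla\varphi_a|\ge1$. Put $\dot\varphi_a=\langle\nabla\varphi_a,v\rangle$.

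\smallskip\noindent\textbf{The set $G$.}
For $r<\eps/2$, let $\mathcal Z(r)$ be the set of states for which either two of the $\varphi_a$ are at most $r$, or $\varphi_a\le r$ and $|\dot\varphi_a|\le r$ for some $a$. A centre cannot be close to two scatterers. For any other two constraints, some disc appears in exactly one of them. Fubini's theorem therefore gives $\leb(\mathcal Z(r))\le\gamma^{-o(1)}r^2$.

An orbit that meets $\mathcal Z(\gamma)$ stays in $\mathcal Z(\gamma^{1-o(1)})$ for the next $\gamma$ units of time. Indeed, all the $\varphi_a$ vary at rate at most $\gamma^{-o(1)}$. So does $|\dot\varphi_a|$ near the wall $a$, unless a different wall is hit, and then two constraints are small throughout that time. By invariance of Lebesgue measure, the orbits meeting $\mathcal Z(\gamma)$ before time $T$ have measure at most $\gamma^{1-o(1)}$.

Divide the intervals between kicks into steps with lengths in $[\gamma^2/2,\gamma^2]$. There are $n\le\gamma^{-2-o(1)}$ steps. Let $G$ be the set of points whose orbit avoids $\mathcal Z(\gamma)$, has $\min_a\varphi_a\ge\gamma^3$ at the endpoints of all steps, and has $\min_a\varphi_a\ge\gamma$ at kinetic time $t$. By invariance again, the complement of $G$ has measure at most $\gamma^{1-o(1)}$.

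\smallskip\noindent\textbf{Regularity.}
Let $f_k$ be the flow over the $k$-th step, and take an orbit from $G$. If the step contains no reflection, then $\varphi_a\ge\gamma^3$ throughout it, since at a smaller interior minimum the orbit would be in $\mathcal Z(\gamma)$.

If it contains a reflection at the wall $a$, then $\varphi_a\le\gamma$ throughout the step. Hence $|\dot\varphi_a|>\gamma$ and all other constraints exceed $\gamma$, so this is the only reflection. It occurs at least $\gamma^{3+o(1)}$ away from both ends of the step. Moving the initial point of the step by at most $\gamma^5$ changes the time of reflection by at most $\gamma^{4-o(1)}$.

In both cases the pattern of reflections is constant on a ball of radius $\gamma^5$. The implicit function theorem, applied to the time of reflection, gives (R1) with $\Lambda=\gamma^{-p}$ for an absolute constant $p\ge5$.

For (R2), follow a tangent vector $(\xi(s),w(s))$ through the step. In free flight $\dot\xi=w$ and $\dot w=0$. At a reflection with inward unit normal $\mathbf n$ and incoming velocity $v$, the point of impact is displaced by $\bar\xi=\xi-v\langle\xi,\mathbf n\rangle/\langle v,\mathbf n\rangle$, and the normal by $\mathbf n'=D\mathbf n\,\bar\xi$. If $R$ is the reflection in $\mathbf n^\perp$, then
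\[
\xi^+=R\xi,\qquad w^+=Rw-2\langle v,\mathbf n'\rangle\mathbf n-2\langle v,\mathbf n\rangle\mathbf n'.
\]
So $|\xi|$ is continuous, and $\mathcal Q$ jumps by $2|\langle v,\mathbf n\rangle|\langle\bar\xi,\mathbf n'\rangle$, which is nonnegative by convexity. The increase of $\mathcal Q$ over the step is thus at least $\int|w|^2\dd s$. This is at least $\gamma^4|w(0)|^2$, and also at least $(\int|w|\dd s)^2\ge(|\xi'|-|\xi|)^2$. Hence (R2) holds.

\smallskip\noindent\textbf{The coupling.}
Fix the values of all the kicks. Let $g_k$ be $f_k$ followed by the kick at the end of the step, if there is one. Theorem~\ref{thm:abstract} applies with $\zeta=\Lambda^2\delta$. Since every fixed power of $\Lambda$ is $\delta^{-o(1)}$, the kicked orbit of $\Theta x$ and the orbit of $x\in G$ satisfy (i)--(iii). For the time $t$, we use that the step containing it has no reflection.

Consider the measure on $G$ with density $\min\{\rho,(\rho\circ\Theta)|\det D\Theta|\}$. By (A3) and Theorem~\ref{thm:abstract}, its mass is at least $1-\gamma^{1-o(1)}$. Both it and its image under the injective map $\Theta$ are dominated by $\rho$. We can therefore couple two points $x,x'$ of density $\rho$ so that $x\in G$ and $x'=\Theta x$ with probability at least $1-\sqrt\gamma$. The construction is measurable in the kicks. Since $x'$ has density $\rho$ for each value of the kicks, it is independent of them.
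\end{proof}

\subsection{Returns to the target before the base}

The shadow of $\CC$ that we use is
\[
B=\{x\in\X:\text{the free orbit of $x$ meets $\CC$ during }[0,h]\}.
\]
The delay between the shadow and the target is at most $\tau\to0$, which corresponds to the first condition of \cite[Theorem 2.7]{BF23}. The second condition resembles the statement that a collision is seldom followed by another one in the same cycle. We cannot quote that theorem, because our dynamics depends on $\eps$ and each visit changes the energies. We prove the required estimates directly.

Consider two discs, started from $\mu_{(a,b)}$. Let $Z$ be the number of encounters of their free orbit in $[0,h]$. Let $\mathcal F$ be the event that their cycle is killed, or has two or more collisions between the discs in $[0,h]$, or has one in $[h,h+\ell]$. Put
\[
\chi(a,b)=\EE(Z-1)_++\PP(\mathcal F).
\]
The next proof follows Dolgopyat and N\'andori \cite{DN16} in discarding almost parallel encounters and varying the speeds along fixed paths.

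\begin{lem}\label{lem:pair}
We have $\iint_{a+b\le M}\chi(a,b)\dd a\dd b\lesssim\eps h\eta$.
\end{lem}

\begin{proof}
The measure $\lambda=\iint_{a+b\le M}\mu_{(a,b)}\dd a\dd b$ is a multiple of Lebesgue measure. Let $\Sigma$ be the surface $q_1-q_2=\eps\mathbf n$, $\mathbf n\in S^1$, within $\{a+b\le M\}$. The flux of $\lambda$ through $\Sigma$ is
\[
\mathrm d\nu=C\eps\,|\langle v_1-v_2,\mathbf n\rangle|\dd q_2\dd\mathbf n\dd v_1\dd v_2.
\]
Let $\Sigma^*$ be the set of points of $\Sigma$, incoming or outgoing, whose free orbit has an encounter in $(0,h]$. We claim that
\begin{equation}\label{eq:recoll}
\nu(\Sigma^*)\lesssim\eps\eta.
\end{equation}

We discard two sets of flux $\lesssim\eps\eta$. The first consists of the points with a centre within $\eta$ of a scatterer. The second consists of the points whose velocities at the next encounter make an angle smaller than $\eta$ modulo $\pi$. To bound the second, note that the map to the next encounter is injective and preserves flux, on the incoming and on the outgoing part of $\Sigma$.

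For the remaining points, both discs move in straight lines until time $s_0=\eta/(10\sqrt M)$, so there is no encounter in $(0,s_0]$. Fix the initial positions and directions. This determines two polygonal paths $\Gamma_1,\Gamma_2$, parametrised by length, which do not depend on the speeds $(u_1,u_2)$. Only $\lesssim h$ segments of each are relevant, and their lengths are bounded. For two segments making an angle at least $\eta$ modulo $\pi$, the set of $(r_1,r_2)$ with $|\Gamma_1(r_1)-\Gamma_2(r_2)|\le\eps$ is covered by $C$ discs of radius $C\eps/\eta$. If $(su_1,su_2)$ lies in such a disc for some $s\ge s_0$, then $(u_1,u_2)$ lies within $C\eps/(\eta s_0)$ of a fixed line. The offending speeds thus have area $\lesssim h^2\eps\eta^{-2}=\eta^2$. This proves \eqref{eq:recoll}.

Every encounter in $[0,h]$ except the last lies in $\Sigma^*$. The same is true of the outgoing state of every collision except the last. By invariance, these two contributions to $\iint\chi$ are at most $2h\nu(\Sigma^*)\lesssim\eps h\eta$. By subinvariance of $\lambda$, collisions in $[h,h+\ell]$ contribute at most $\ell\nu(\Sigma)\lesssim\eps\ell=\eps h\eta$, and killing contributes $\lesssim\eps^2+\delta$.
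\end{proof}

Define
\[
\mathcal B=\big\{(a,b):a+b\le M,\ \text{and}\ \chi(a,b)>\eps h\sqrt\eta\ \text{ or }\ \min\{a,b\}<\eta^2\big\}.
\]
By Lemma~\ref{lem:pair}, $\mathcal B$ has area $\lesssim\sqrt\eta$. We call $E$ \emph{good} if $(E_i,E_j)\notin\mathcal B$ for all $i\ne j$.

\subsection{The law of the induced system}

Let $\Pi$ be the transition kernel of one cycle, restricted to the event that the cycle is not killed and has at most one collision between discs.

\begin{prop}\label{prop:cycle}
For every good $E$,
\[
\Big\|\mu_E\Pi-\int P_\tau(E,\mathrm dE')\,\mu_{E'}\Big\|\lesssim\eps h\sqrt\eta.
\]
\end{prop}

\begin{proof}
Start from $\mu_E$. For a pair of discs $I$, define $Z_I$ and $\mathcal F_I$ as above, using only the initial data and kicks of these two discs. Let $B_I$ be the event that their free orbits come into contact during $[0,h]$, so that $B=\bigcup_IB_I$. Call \emph{$I$-cycle} the cycle of all $N$ discs in which only the discs of $I$ interact.

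Any other pair $I'$ contains a disc outside $I$. In the free cycle and in the $I$-cycle, that disc moves freely and independently of all the others. Let $\mathcal F_I'$ be the event that $B_I$ occurs and another pair comes into contact in the $I$-cycle. Two applications of \eqref{eq:contact} give
\begin{equation}\label{eq:cross}
\mu_E(B_I\cap B_{I'})\lesssim(\eps h)^2,\qquad\PP(\mathcal F_I')\lesssim(\eps h)^2.
\end{equation}
Suppose that none of the events $\mathcal F_I,\mathcal F_I'$ occurs. If no $B_I$ occurs, the true cycle is the free cycle. If some $B_I$ occurs, the true cycle is the $I$-cycle. In both cases it is not killed, it has at most one collision between discs, and it has none in $[h,h+\ell]$.

For $I=\{i,j\}$, the mean number of encounters in $[0,h]$ with normal $\mathbf n$ and directions $\vartheta_i,\vartheta_j$ is given by the flux
\[
h\eps\,\langle v_j-v_i,\mathbf n\rangle_+\,\frac{|\D\cap(\D-\eps\mathbf n)|}{|\D|^2}\dd\mathbf n\,\frac{\mathrm d\vartheta_i\dd\vartheta_j}{4\pi^2}.
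\]
Mark each encounter with the energy vector that a collision would produce, and put $\tau_0=h/t_\eps$. Comparing with \eqref{eq:J} and summing over pairs, the mean measure of the marks lies between $(1-C\eps)\tau_0\mathcal J(E,\cdot)$ and $\tau_0\mathcal J(E,\cdot)$. Let $\Upsilon\lesssim1$ be the total mass of $\mathcal J(E,\cdot)$. We draw three conclusions.

First, on the event of exactly one collision in $[0,h]$, the law of the energies at time $h$ is at most $\tau_0\mathcal J(E,\cdot)$. Second, by Lemma~\ref{lem:J}, the probability that this collision produces an energy below $\eta^2$ is $\lesssim\eps h\eta$. Third, we have $\PP(Z_I\ge1)=\EE Z_I-\EE(Z_I-1)_+$. Bonferroni's inequality, \eqref{eq:cross} and the goodness of $E$ then give
\begin{equation}\label{eq:shadowsize}
\tau_0\Upsilon-\mu_E(B)\lesssim\eps h\sqrt\eta.
\end{equation}

Let $\sigma$ be the law of the final state, restricted to the event that no $\mathcal F_I$ or $\mathcal F_I'$ occurs and all energies at time $h$ are at least $\eta^2$. Then $\sigma\le\mu_E\Pi$ and $1-\|\sigma\|\lesssim\eps h\sqrt\eta$. Conditioning on the state at time $h$ and applying Lemma~\ref{lem:refresh}, we obtain
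\[
\sigma\le(1+\delta)^N\Big((1-\mu_E(B))\,\mu_E+\tau_0\int\mathcal J(E,\mathrm dE')\,\mu_{E'}\Big).
\]
By \eqref{eq:shadowsize}, $\sigma$ is dominated, up to a measure of mass $\lesssim\eps h\sqrt\eta$, by the probability measure
\[
\bar\sigma=(1-\tau_0\Upsilon)\,\mu_E+\tau_0\int\mathcal J(E,\mathrm dE')\,\mu_{E'}.
\]
Comparing masses gives $\|\mu_E\Pi-\bar\sigma\|\lesssim\eps h\sqrt\eta$. Finally, all jump rates are $\lesssim1$, so the distance from $\bar\sigma$ to $\int P_\tau(E,\mathrm dE')\mu_{E'}$ is $\lesssim\tau^2+(\tau-\tau_0)\lesssim\eps h\eta$.
\end{proof}

Put $k_*=\lceil M^7/\tau\rceil$, so that $k_*\eps h\lesssim1$.

\begin{prop}\label{prop:chain}
Let $X_0$ have an admissible density and let $1\le k\le k_*$. Take the law of $(E(X_0),\dots,E(X_k),X_k)$, restricted to the event that the first $k$ cycles are not killed and have at most one collision between discs each. Its distance from the law of $(\K(0),\dots,\K(k\tau),y)$, where $y$ has conditional law $\mu_{\K(k\tau)}$, is $\lesssim\eta^{1/8}$.
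\end{prop}

\begin{proof}
Let $\nu_k$ and $\nu_k'$ be these two laws, further restricted to the event that the energy vectors with indices $1,\dots,k-1$ are good.

Consider the first cycle. By (A1), (A2) and \eqref{eq:contact}, outside an event of probability $\lesssim\eps h+\eta^2$ it is free and not killed, and all energies are at least $\eta^2$. The process $\K$ jumps before time $\tau$ with probability $\lesssim\eps h$. Lemma~\ref{lem:refresh} and a comparison of masses give $\|\nu_1-\nu_1'\|\lesssim\eta^2$.

To pass from $\nu_k$ to $\nu_{k+1}$, we restrict to good $E(X_k)$ and apply $\Pi$. This operation does not increase total variation distances. By Proposition~\ref{prop:cycle}, it sends $\nu_k'$ to within $\lesssim\eps h\sqrt\eta$ of $\nu_{k+1}'$. Hence $\|\nu_k-\nu_k'\|\lesssim\sqrt\eta$ for $k\le k_*$. By Lemma~\ref{lem:avoid}, $1-\|\nu_k'\|\lesssim\eta^{1/8}$, and the restriction to good vectors can be removed at this cost.
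\end{proof}

\subsection{Reconstruction of the deterministic evolution}

\begin{proof}[Proof of Theorem~\ref{thm:kac}]
Choose $\kappa$ so small that $\tau<\sqrt\eps$ and that all the errors $\lesssim\eta^{1/8}$ in the proof are at most $M^{-2}$. Gluing the couplings of Propositions~\ref{prop:shadow} and~\ref{prop:chain} gives (i).

Let $\rho_t$ be the law of the kicked flow at kinetic time $t$. By Proposition~\ref{prop:shadow}, (ii) and (iii) follow if $\rho_t$ is within $CM^{-2}$ of the stated laws.

Suppose first that $\tau\le t\le k_*\tau$, and let $k=\lfloor t/\tau\rfloor$. By Proposition~\ref{prop:chain}, $\rho_{k\tau}$ is within $M^{-2}$ of $\EE\mu_{\K(k\tau)}$. Starting from any $\mu_E$, the next cycle is free and not killed outside an event of probability $\lesssim\eps h$, by \eqref{eq:contact}. The free cycle has law at most $\mu_E$ at all times. Also, $\K$ jumps in $[k\tau,t]$ with probability $\lesssim\eps h$. This proves (ii) in this range.

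Now let $t\ge k_*\tau\ge M^7$. By (A2), the total energy is below $M^{-3}$ with probability at most $CM^{-5}$. On the remaining energy levels, the gap in (P2) is at least $cM^{-5}$. By (A3), $\K(0)$ has density at most $e^{CM}$, and its support has volume at most $M^N/N!\le e^M$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:equil}
\|\EE\mu_{\K(t)}-\mu_\infty\|\le CM^{-5}+e^{CM-cM^2}.
\end{equation}
In particular $\|\rho_{k_*\tau}-\mu_\infty\|\le CM^{-2}$. Since $\mu_\infty$ is subinvariant for the kicked flow, $\rho_t$ is dominated by $\mu_\infty$ plus a measure of mass $CM^{-2}$ at all later times. For $t\le e^M$ it has mass at least $1-\sqrt\gamma$, by Proposition~\ref{prop:shadow}. Hence $\|\rho_t-\mu_\infty\|\le CM^{-2}$. Together with \eqref{eq:equil}, this proves (iii) and the rest of (ii).
\end{proof}

\section{The Boltzmann equation on stretched exponential time scales}\label{sec:boltz}

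Let $F$ be a compactly supported Lipschitz probability density on $\D\times\R^2$. Constants may now depend on $F$. Let $f_0$ be the average over rotations of the velocity marginal of $F$. Let $f_t$ be the energy conserving solution, with initial datum $f_0$, of the hard disc Boltzmann equation
\begin{equation}\label{eq:boltz}
\partial_tf(v)=\int_{\R^2}\int_{S^1}\langle v-v_*,\mathbf n\rangle_+\big(f(v')f(v_*')-f(v)f(v_*)\big)\dd\mathbf n\dd v_*,
\end{equation}
where $v'=v-\langle v-v_*,\mathbf n\rangle\mathbf n$ and $v_*'=v+v_*-v'$. We use two standard facts. Measure solutions of \eqref{eq:boltz} with finite, conserved mass and energy exist and are unique \cite{LM12}. When the initial datum has finite entropy and fourth moment, they satisfy the entropy inequality of the $H$-theorem \cite{Ark72,Vil02}.

\begin{thm}\label{thm:boltz}
Let $\kappa$ be as in Theorem~\ref{thm:kac}. Let $\eps\to0$ and $N\to\infty$ with $N\le\eps^{-\kappa/2}$. Start the hard disc flow from $F^{\otimes N}$, conditioned on the discs being disjoint. Then, for every bounded Lipschitz function $\varphi$,
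\[
\sup_{\sqrt\eps\le t\le\exp(\eps^{-\kappa})}\EE\,\bigg|\frac1N\sum_{i=1}^N\varphi\big(q_i(t),v_i(t)\big)-\frac1{|\D|}\int_\D\int_{\R^2}\varphi(q,v)f_t(v)\dd v\dd q\bigg|\longrightarrow0.
\]
\end{thm}

It remains to prove propagation of chaos for $\K$, uniformly in time. For the usual Kac process, see \cite{Szn84} for bounded times and \cite{MM13} for all times. Our process has isotropic directions, so we include a proof, based on the martingale method of \cite{Szn84} and on Povzner's moment estimate.

For rotation invariant solutions, \eqref{eq:boltz} is equivalent to the following equation for the law $g_t$ of the energy, with $\varphi$ bounded and continuous:
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\langle g_t,\varphi\rangle=\iiint\big(\varphi(a')-\varphi(a)\big)J(a,b;\mathrm da')\,g_t(\mathrm da)\,g_t(\mathrm db).
\end{equation}
We write $m_p(g)=\int a^pg(\mathrm da)$, and $e_0>0$ for the mean energy of $F$. The bounds of Lemma~\ref{lem:J} extend by continuity to $ab=0<a+b$.

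\subsection{Solutions defined for all real times}

\begin{lem}\label{lem:eternal}
Let $(g_t)_{t\in\R}$ be probability measures solving \eqref{eq:weak}, with $m_1(g_t)=e_0$ and $\sup_tm_2(g_t)<\infty$. Then every $g_t$ is the exponential law of mean $e_0$.
\end{lem}

\begin{proof}
H\"older's inequality gives $m_{1/2}\ge m_1^{3/2}m_2^{-1/2}\ge c$. The integrated form of \eqref{eq:weak} is an identity between finite measures, so it applies to indicator functions. By Lemma~\ref{lem:J},
\[
\frac{\mathrm d}{\mathrm dt}g_t(A)\le C\sqrt{|A|}-c\,g_t(A).
\]
Integrating from $-\infty$ gives $g_t(A)\le C\sqrt{|A|}$. So the $g_t$ have densities bounded in $L^{3/2}$, and the entropy $H(g_t)=\int g_t\log g_t$ is bounded.

By the $H$-theorem, $H(g_t)$ is nonincreasing, and the entropy production tends to $0$ along a sequence $s_k\to-\infty$. We use the lower bound of Lemma~\ref{lem:J} and the inequality $(x-y)\log(x/y)\ge(\sqrt x-\sqrt y)^2$. For $g=g_{s_k}$, they give
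\[
\iint\sqrt{a+b}\;\frac1{a+b}\int_0^{a+b}\Big(\sqrt{g(a)g(b)}-\sqrt{g(a')g(a+b-a')}\Big)^2\dd a'\dd a\dd b\longrightarrow0.
\]
The weight $\sqrt{a+b}$ can be dropped, because $g\otimes g\{a+b<r\}\le Cr$. Let $G_k(s)$ be the average of $g_{s_k}\otimes g_{s_k}$ over the segment $a+b=s$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:product}
\iint\big|g_{s_k}(a)g_{s_k}(b)-G_k(a+b)\big|\dd a\dd b\longrightarrow0.
\end{equation}
So $g_{s_k}$ is asymptotic in $L^1$ to the nonincreasing probability density $a\mapsto\int_a^\infty G_k$. By Helly's theorem and the bounds on the $L^{3/2}$ norm and on $m_2$, a subsequence converges in $L^1$ to a nonincreasing density $g$ of mean $e_0$. The same bounds give $H(g_{s_k})\to H(g)$.

By \eqref{eq:product}, $g(a)g(b)$ is almost everywhere a function of $a+b$, so $g$ is exponential. Thus $H(g_t)\le H(g)$ for all $t$. The exponential law is the unique minimiser of $H$ at given mean, and the lemma follows.
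\end{proof}

\subsection{Propagation of chaos for all times}

\begin{prop}\label{prop:chaos}
Let $g_t$ be the law of the energy under $f_t$. Start $\K$ from $g_0^{\otimes N}$ and put $\pi^N_t=\frac1N\sum_i\delta_{\K_i(t)}$. For every bounded continuous $\varphi$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\EE\big|\langle\pi_t^N-g_t,\varphi\rangle\big|=0.
\]
\end{prop}

\begin{proof}
The mean $m_1(\pi_t^N)$ is constant in time, is bounded by $C$, and tends to $e_0$ in probability. A jump changes $a^2+b^2$ by $2ab-2a'b'$, where $b'=a+b-a'$. By Lemma~\ref{lem:J},
\[
\int(2ab-2a'b')\,J(a,b;\mathrm da')\le C\big(a^{3/2}b+ab^{3/2}\big)-c(a+b)^{5/2}.
\]
Hence the drift of $m_2(\pi_t^N)$ is at most
\begin{equation}\label{eq:povzner}
Cm_{3/2}-cm_{5/2}\le C'-m_2-c'm_{5/2}.
\end{equation}
It follows that $\EE m_2(\pi_t^N)$ and $\EE\int_t^{t+1}m_{5/2}(\pi_s^N)\dd s$ are bounded uniformly in $t$ and $N$.

The drift of $\langle\pi_t^N,\varphi\rangle$ is the right side of \eqref{eq:weak}, evaluated at $\pi^N_t$, up to $O(1/N)$. This expression is bounded and continuous on the weakly compact set $\{m_1\le C\}$. The martingale part has variance $O(1/N)$ on intervals of bounded length. So, for any times $t_N\ge0$, the processes $\pi^N_{t_N+\cdot}$ are tight, and their limit points are almost surely continuous solutions of \eqref{eq:weak}.

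By the moment bounds, a limit point has $m_1=e_0$ almost surely and $\EE m_2\le C$ at each fixed time. Also, $m_{5/2}$ is almost surely locally integrable in time. We may therefore use $\varphi(a)=a$ and $\varphi(a)=a^2$ in \eqref{eq:weak}, by truncation. Thus the energy is conserved, and $\frac{\mathrm d}{\mathrm dt}m_2\le C'-m_2$ as in \eqref{eq:povzner}.

Taking $t_N=0$ and using uniqueness, we find that $\pi_t^N\to g_t$ in probability, uniformly on bounded intervals. If $t_N\to\infty$, a limit point is defined on all of $\R$. By Fatou's lemma, $\liminf_{t\to-\infty}m_2<\infty$ almost surely, and the differential inequality then gives $m_2\le C'$ at all times. By Lemma~\ref{lem:eternal}, $\pi^N_{t_N}$ converges in probability to the exponential law of mean $e_0$.

Given $t_j\to\infty$, choose $N_j$ increasing so fast that $\pi^{N_j}_{t_j}-g_{t_j}\to0$ in probability. The previous paragraph then shows that $g_{t_j}$ tends to the same exponential law. Hence $\EE|\langle\pi^N_{t_N}-g_{t_N},\varphi\rangle|\to0$ along every sequence $t_N$, which is the claim.
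\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boltz}]
Under $F^{\otimes N}$ the discs are disjoint with probability $1-O(N^2\eps^2)$. Since $N\le\sqrt M$, the conditioned density is admissible for small $\eps$. The law of its energies is within $O(N^2\eps^2)$ of $g_0^{\otimes N}$.

By Theorem~\ref{thm:kac}(ii), we may replace $x(t)$ by a point with conditional law $\mu_{\K(t)}$, where $\K$ starts from $g_0^{\otimes N}$. The error tends to $0$ uniformly in the stated range of $t$. Given $\K(t)$, the positions and directions are independent with law $m$. So the empirical average of $\varphi$ is within $O(N^{-1/2})$, in mean, of $\langle\pi_t^N,\bar\varphi\rangle$, where $\bar\varphi(a)$ is the $m$-average of $\varphi$ at energy $a$. Now apply Proposition~\ref{prop:chaos} to $\bar\varphi$.
\end{proof}

\end{document}
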